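\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\title{Finite symmetries and infinitely many simple Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-cyclic finite subgroup of $U(n)$ acting freely on $S^{2n-1}$.
We prove that every contact form defining the standard contact structure on $S^{2n-1}/\Gamma$
has infinitely many simple Reeb orbits. So lens spaces are the only such quotients
carrying a Reeb flow with finitely many closed orbits.
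This follows from a theorem about hypersurfaces of restricted contact type in $\C^n$
with unitary or anti-unitary symmetries.
The same theorem gives infinitely many periodic orbits at a fixed energy for a large class of symmetric mechanical systems,
and a new proof of the Bangert--Franks theorem on closed geodesics on the two-sphere.
No convexity, index or non-degeneracy condition is assumed.
The proof combines bounds on the local homology of iterated orbits with the case of equality in the Smith inequality.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns Reeb flows on hypersurfaces in $\C^n$ which have a finite group of linear symmetries.
Let $W \subset \C^n$ be a compact domain with smooth boundary and let $\omega$ be the standard symplectic form.
We say that $\partial W$ has \emph{restricted contact type} if there is a vector field $Y$ on $\C^n$
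with $\mathcal L_Y\omega=\omega$ which points strictly out of $W$ along $\partial W$.
Then $W$ is a Liouville domain and $\alpha := (\iota_Y\omega)|_{\partial W}$ is a contact form.
Star-shaped domains are the basic examples.
By a \emph{simple Reeb orbit} we mean the image of a closed trajectory of the Reeb flow of $\alpha$.
These are the closed characteristics of $\partial W$, so they do not depend on $Y$.

McLean \cite{McLean} showed that the boundary of a Liouville domain has infinitely many simple Reeb orbits,
for every contact form, as soon as its symplectic homology is large enough.
This extends the theorem of Gromoll and Meyer on closed geodesics \cite{GM2}; see also \cite{HM}.
For our domains symplectic homology vanishes, so that criterion says nothing.
Some hypothesis is certainly needed, because an ellipsoid with rationally independent periods has only $n$ simple Reeb orbits.
We show that symmetry can take the place of large homology.

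Throughout, $\Gamma$ is a finite group of real linear maps of $\C^n$, each of which is unitary or anti-unitary.
For a prime $q$ we call $\Gamma$ \emph{$q$-hyperelementary} if it contains a unitary element $c$ of order prime to $q$
such that $\langle c\rangle$ is normal in $\Gamma$ and $\Gamma/\langle c\rangle$ is a $q$-group.
We call $\Gamma$ \emph{hyperelementary} if this holds for some $q$.
For instance, every group of prime power order is hyperelementary.
Our main result is this:

\begin{theorem}\label{theorem:main}
Suppose that $\Gamma$ is hyperelementary and that no complex line through the origin is $\Gamma$-invariant.
Let $W\subset \C^n$ be a $\Gamma$-invariant compact domain containing the origin whose boundary has restricted contact type.
Then $\partial W$ has infinitely many simple Reeb orbits.
\end{theorem}

The orbits may be arbitrarily degenerate, and nothing is assumed about their indices or about the topology of $W$.
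We deduce Theorem \ref{theorem:main} from the next statement, in which $W^\Gamma$ is the fixed point set and $\chi$ is the Euler characteristic.

\begin{theorem}\label{theorem:invariant}
Suppose that $\Gamma$ is $q$-hyperelementary. Let $W\subset\C^n$ be a $\Gamma$-invariant compact domain
whose boundary has restricted contact type, and suppose that $q$ does not divide $\chi(W^\Gamma)$.
If $\partial W$ has only finitely many simple Reeb orbits, then one of them is $\Gamma$-invariant.
\end{theorem}

The proof goes as follows when $\Gamma$ is a $q$-group.
We use a finite dimensional model $V(a)$ for filtered Floer cohomology, where $a$ is an action level.
If there are finitely many simple orbits then $\dim V(a)$ is bounded.
With coefficients in $\F_p$, the Smith inequality says that this dimension cannot drop when time and action are multiplied by $p$.
So the Smith inequality must be an equality on long intervals of action.
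On such an interval the change in the Poincar\'e polynomial of $V(a)$ is given by an exact formula in terms of the local cohomology of the orbits.
If no orbit is invariant, this change is divisible by $q$.
On the other hand the generators of $V(a)$ are forced to drift upwards in degree.
Hence all the Betti numbers of $V(a)$ are divisible by $q$, which contradicts a calculation of the Euler characteristic.

Suppose that $\Gamma\subset U(n)$ acts freely on $S^{2n-1}$. The quotient is the link of the singularity $\C^n/\Gamma$,
and it inherits a standard contact structure. Theorem \ref{theorem:main} settles completely which of these contact manifolds
force infinitely many orbits.

\begin{corollary}\label{corollary:spaceforms}
Let $\Gamma\subset U(n)$ be a finite group acting freely on $S^{2n-1}$.
The standard contact structure on $S^{2n-1}/\Gamma$ is defined by some contact form with finitely many simple Reeb orbits
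if and only if $\Gamma$ is cyclic.
\end{corollary}

Time reversal is an anti-unitary symmetry of every mechanical system. Combining it with one rotation gives:

\begin{corollary}\label{corollary:mechanical}
Let $U:\R^n\to\R$ be a smooth function which is invariant under an orthogonal map with no real eigenvector.
Let $e>U(0)$ be a regular value of $U$, and suppose that the component $\Omega$ of $\{U\le e\}$ containing $0$ is compact.
Then the equation $\ddot\xi=-\nabla U(\xi)$ has infinitely many geometrically distinct periodic solutions of energy $e$ in $\Omega$.
\end{corollary}

This applies, for example, to a periodic Fermi--Pasta--Ulam chain with an odd number of identical particles
(at least three) and fixed centre of mass. The symmetry is the cyclic shift.
Finally, one anti-unitary map can be enough.

\begin{corollary}\label{corollary:quaternionic}
Let $J$ be an anti-unitary map of $\C^n$ with $J^2=-1$.
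Every smooth $J$-invariant star-shaped hypersurface has infinitely many simple Reeb orbits.
\end{corollary}

For $n=2$ this contains the theorem of Bangert \cite{Bangert} and Franks \cite{Franks}
that every Riemannian two-sphere has infinitely many closed geodesics.
Our proof of it uses no surface of section. The corollaries are proved in Section \ref{section:applications}.

In dimension three, Corollaries \ref{corollary:spaceforms} and \ref{corollary:quaternionic} follow from
the work of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL1,CHHL2}, whose methods are special to that dimension.
In higher dimensions the closest work is that of \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} (see also \cite{CGG2}).
They prove that if a \emph{dynamically convex} star-shaped hypersurface has finitely many simple orbits,
then its filtered symplectic homology is one dimensional and its homologically visible orbits have distinct periods.
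This implies Theorem \ref{theorem:main} for dynamically convex star-shaped hypersurfaces, even when $\Gamma$ is not hyperelementary.
Other criteria, such as the one in \cite{CGGM}, also restrict the indices of the orbits.
The preprints \cite{OpenAI} and \cite{CDZ} give infinitely many closed geodesics for every Riemannian metric
on a sphere and on a simply connected compact rank one symmetric space, respectively.
They meet our results only in the case of the two-sphere, and we do not use them.

Several ingredients are borrowed.
The idea of playing the Smith inequality against a uniform bound on the lengths of bars is taken from \cite{CGG1},
and goes back to Shelukhin's work on the Hofer--Zehnder conjecture \cite{Shelukhin}.
Localization at a prime was used earlier for closed geodesics by Hingston \cite{Hingston}.
The bound on bars is a version of results in \cite{Usher,GS}.
The bound on the local cohomology of iterates is the argument of \cite{GM2}; its Floer theoretic forms are in \cite{GG,McLean}.
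What differs from \cite{CGG1} is that we never determine $\dim V(a)$ and never use an index.
We use the equality case of the Smith inequality instead, and draw a congruence from it.

The method has limits. It does not treat groups which have an invariant line.
It also misses groups such as $A_4$ acting irreducibly on $\C^3$, for which each hyperelementary subgroup has an invariant line.
It gives no growth rate for the number of orbits.

\section{Definition of our cohomology groups}

From now until the end of Section \ref{section:mainproof},
$\Gamma$ is $q$-hyperelementary with distinguished element $c$,
and $W$ is a $\Gamma$-invariant compact domain whose boundary has restricted contact type.
We assume that $\partial W$ has exactly $N<\infty$ simple Reeb orbits.
We write $T_\gamma$ for the period of a simple orbit $\gamma$, and we fix $T>0$ with $T\le T_\gamma$ for all $\gamma$.

\subsection{The Hamiltonian}

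The push forward of $Y$ by a symplectic or anti-symplectic map still satisfies $\mathcal L_Y\omega=\omega$.
So after averaging we can assume that $Y$ is $\Gamma$-invariant.
Its flow identifies a collar on the outside of $W$ with $[1,r_1]\times\partial W$,
where $\iota_Y\omega=r\alpha$ and the coordinate $r$ is $\Gamma$-invariant.
Choose $r_0\in(1,r_1)$ and a smooth function $h:\R\to[-1,0]$ such that
\begin{itemize}
\item $h(r)=-1$ for $r\le1$ and $h(r)=0$ for $r\ge r_1$;
\item $h''>0$ on $(1,r_0)$ and $h''<0$ on $(r_0,r_1)$.
\end{itemize}
Let $H:\C^n\to\R$ be equal to $-1$ on $W$, to $h(r)$ on the collar and to $0$ elsewhere.

Put $S^1=\R/\Z$. For a Hamiltonian $F:S^1\times\C^n\to\R$ and a loop $x(t)=\sum_k x_ke^{2\pi ikt}$, the \emph{action} is
\[
\mathcal A_F(x):=\pi\sum_k k|x_k|^2-\int_0^1F(t,x(t))\,dt .
\]
The first term is the integral over $x$ of any primitive of $\omega$.
The critical points of $\mathcal A_F$ are the $1$-periodic solutions of $\dot x=i\nabla F$.

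Let $\tau>0$. The constant orbits of $\tau H$ have action $\tau$ or $0$.
Any other $1$-periodic orbit lies on a level $r\in(1,r_1)$ and runs $j\ge1$ times around a simple Reeb orbit $\gamma$, where
\begin{equation}\label{eq:period}
\tau h'(r)=jT_\gamma .
\end{equation}
We call $j$ its \emph{multiplicity}. Its action is $\tau\rho(r)$, where $\rho(r):=rh'(r)-h(r)$.
Since $\rho'=rh''$, the function $\rho$ increases from $1$ on $[1,r_0]$ and then decreases strictly to $0$ on $[r_0,r_1]$.
So an orbit with action in $(0,\tau)$ has $r\in(r_0,r_1)$, and it is determined up to a shift in time by $\gamma$ and $j$.
On this range $\rho'/h''=r\ge1$. This gives:

\begin{lemma}\label{lemma:spacing}
Suppose that two $1$-periodic orbits of $\tau H$ with actions in $(0,\tau)$ cover the same simple Reeb orbit
with multiplicities $j$ and $j'$. Then their actions differ by at least $|j-j'|T$.
\end{lemma}

\subsection{Finite dimensional reduction}

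We use the saddle point reduction of Amann, Conley and Zehnder \cite{AZ,CZ}.
Let $E_K$ be the space of loops with $x_k=0$ for $|k|>K$, with the $L^2$ inner product, and let $\Pi$ be the projection onto it.
Suppose that $F$ is smooth and compactly supported, and that the norm of its Hessian in the $\C^n$ variable
is everywhere less than $2\pi(K+1)$.
For $z\in E_K$, the function $w\mapsto\mathcal A_F(z+w)$ on the remaining modes is uniformly convex in the modes $k>K$
and uniformly concave in the modes $k<-K$. It has a unique critical point $w(z)$, which depends smoothly on $z$ in $H^1$.
The \emph{reduction} of $F$ is the smooth function
\[
f:E_K\to\R,\qquad f(z):=\mathcal A_F(z+w(z))=\min_{w^+}\max_{w^-}\mathcal A_F(z+w^++w^-).
\]
Writing $\Lambda=-i\,d/dt$, we have
\[
\Lambda w(z)=(1-\Pi)\nabla F(z+w(z)),\qquad \nabla f(z)=\Lambda z-\Pi\nabla F(z+w(z)).
\]
We need three properties.
\begin{enumerate}
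\item[(R1)] The projection $\Pi$ identifies the $1$-periodic orbits of $F$ with the critical points of $f$, and actions with critical values.
It identifies the $1$-periodic solutions of the linearized equation with the null space of the Hessian.
\item[(R2)] If $f,f'$ are the reductions of $F,F'$ to the same space $E_K$,
then $|f-f'|\le\int_0^1\max|F(t,\cdot)-F'(t,\cdot)|\,dt$.
\item[(R3)] If $a>0$, $f(z_\nu)\ge a$ and $\nabla f(z_\nu)\to0$, then $z_\nu$ has a convergent subsequence.
\end{enumerate}
The first is standard and the second follows from the min-max formula.
For the third, $\nabla F$ is bounded, so $\Lambda z_\nu$ is bounded and $w(z_\nu)$ is bounded in $H^1$.
If the mean value of $z_\nu$ went to infinity along a subsequence, then $z_\nu+w(z_\nu)$ would leave the support of $F$.
We would then have $w(z_\nu)=0$ and $\Lambda z_\nu\to0$, and so $f(z_\nu)\to0$.

Choose a compactly supported autonomous Hamiltonian $G$ whose time one map displaces $\supp H$ from itself.
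A linear function cut off far away will do.
Let $B>0$ bound the Hessians of $H$ and $G$.
We define $E^\tau:=E_{\lfloor B\tau\rfloor}$, and we let $f_\tau:E^\tau\to\R$ be the reduction of $\tau H$.

The circle acts on loops by shifting time. A unitary $g\in\Gamma$ acts by $x(t)\mapsto gx(t)$,
and an anti-unitary one acts by $x(t)\mapsto gx(-t)$.
These actions are orthogonal on $E^\tau$ and preserve $f_\tau$, because $w(z)$ is unique.
The element $c$ commutes with $S^1$.

Let $\mu_m\subset S^1$ be the subgroup of order $m$.
Since $\lfloor\lfloor B\tau\rfloor/m\rfloor=\lfloor B\tau/m\rfloor$,
the map $z\mapsto z(m\,\cdot)$ is an isometry from $E^{\tau/m}$ onto the fixed space of $\mu_m$ in $E^\tau$.
Using the uniqueness of $w$ again, we get
\begin{equation}\label{eq:iteration}
f_\tau(z(m\,\cdot))=m\,f_{\tau/m}(z).
\end{equation}
In particular, if $a$ is a regular value of $f_\tau$ then $a/m$ is a regular value of $f_{\tau/m}$.
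On constant loops $f_\tau=-\tau H$.

\subsection{Filtered groups}

For $a>0$ and a field $\K$ we define
\[
X_\tau^a:=\{f_\tau\le a\},\qquad V^*_\tau(a):=H^*(E^\tau,X^a_\tau;\K).
\]
Let $a$ be a regular value, and consider any finite group of orthogonal symmetries of $f_\tau$.
By (R3) and equivariant Morse theory \cite{Wasserman}, $E^\tau$ is obtained from $X^a_\tau$, up to equivariant homotopy,
by attaching finitely many equivariant cells.
In particular $V^*_\tau(a)$ is finite dimensional.

\begin{lemma}\label{lemma:vanishing}
There are constants $L,a_*>0$ with the following property.
If $\tau\ge5$, $a>a_*$ and $a'\ge a+L$, then the natural map $V^*_\tau(a')\to V^*_\tau(a)$ is zero over every field.
\end{lemma}

\begin{proof}
Choose smooth functions $\beta_1,\beta_2:S^1\to[0,1]$ as follows.
The function $\beta_1$ is supported in $(0,2/\tau)$ and has integral $1/\tau$.
The function $\beta_2$ vanishes on $[0,2/\tau]$ and equals $1$ outside $[-1/\tau,3/\tau]$.
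Put $F:=\tau\beta_1G+\tau\beta_2H$.
Its Hessian is bounded by $B\tau$, so it has a reduction $f'$ to $E^\tau$.
By (R2) we have $|f'-f_\tau|\le L/2$, where $L:=2\max|G|+8$.

The time one map of $F$ is $\phi_H^\sigma\circ\phi_G^1$ for some $\sigma$, where $\phi$ denotes the Hamiltonian flow.
Let $y$ be a fixed point. If $\phi^1_G(y)$ were in $\supp H$, then so would be $y$, which contradicts the choice of $G$.
So $\phi^1_G(y)=y\notin\supp H$, and the action of the orbit of $y$ is its action as an orbit of $G$.
The actions of the $1$-periodic orbits of $G$ are bounded above by some $a_*>0$ which does not depend on $\tau$.
Hence $f'$ has no critical value above $a_*$.
By (R3), the pair $(E^\tau,\{f'\le a+L/2\})$ has no cohomology.
Our map factors through this pair, since $X^a_\tau\subset\{f'\le a+L/2\}\subset X_\tau^{a'}$.
\end{proof}

Let $p$ be a prime not dividing $|\Gamma|$.
If $c$ acts on a finite dimensional $\F_p$-vector space $A$, we write $\ch A$ for the value of the Brauer character at $c$.
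This is the sum of the eigenvalues of $c$, lifted to complex roots of unity \cite[Section 18.1]{Serre}.
It lies in the ring $\mathcal O:=\Z[e^{2\pi i/|\Gamma|}]$ and is additive in short exact sequences.
If $A$ is the reduction modulo $p$ of a free $\Z_{(p)}$-module with an action of $c$, then $\ch A$ is the trace of $c$ on that module.
For a graded space we put $\ch A^*:=\sum_i(\ch A^i)s^i$.
When $\Gamma$ is a $q$-group we have $c=1$, and $\ch A^*$ is just the Poincar\'e series.

\begin{lemma}\label{lemma:euler}
Let $\K=\F_p$ with $p\nmid|\Gamma|$, and let $a\in(0,\tau)$ be a regular value of $f_\tau$. Then
\[
\sum_i(-1)^i\ch V^i_\tau(a)=\chi(W^c),\qquad\text{and}\qquad \chi(W^c)\equiv\chi(W^\Gamma)\pmod q .
\]
\end{lemma}

\begin{proof}
The relative cellular cochain groups are permutation modules for $\langle c\rangle$.
So the alternating sum is the Euler characteristic of the fixed pair $((E^\tau)^c,(X_\tau^a)^c)$.
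For any prime $\ell>B\tau$, the group $\mu_\ell$ acts on this pair and fixes only constant loops.
Hence this Euler characteristic is congruent modulo $\ell$ to that of the pair of constant loops in it.
This holds for all large $\ell$, so the two are equal.

The pair of constant loops is $(P,P\cap\{H\ge-a/\tau\})$, where $P\subset\C^n$ is the fixed space of $c$.
The flow of $Y$ preserves $P$, and it shows that $P\cap\{H\le-a/\tau\}$ is a compact domain in $P$ diffeomorphic to $W^c$.
Since $P$ has even real dimension, excision and Lefschetz duality give $\chi(W^c)$.
The congruence holds because the $q$-group $\Gamma/\langle c\rangle$ acts smoothly on the compact manifold $W^c$ with fixed set $W^\Gamma$.
\end{proof}

\subsection{Local groups}

The critical points of $f_\tau$ with values in $(0,\tau)$ form finitely many free-standing $S^1$-orbits,
one for each admissible pair $(\gamma,j)$. We call them \emph{critical circles}.
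Let $Z$ be one of them, with value $b$ and multiplicity $j$. Each point $z\in Z$ has stabilizer $\mu_j$ in $S^1$.
Let $S_z$ be a small ball centred at $z$ in the affine hyperplane orthogonal to $\dot z$.
Then $\mathcal N:=S^1\times_{\mu_j}S_z$ is a tubular neighbourhood of $Z$, and $z$ is an isolated critical point of $f_\tau|_{S_z}$.
With any coefficients we define
\begin{align*}
I^*(z)&:=H^*\big(S_z\cap X_\tau^b,\;(S_z\cap X_\tau^b)\setminus\{z\}\big),\\
I^*(Z)&:=H^*\big(\mathcal N\cap X_\tau^b,\;(\mathcal N\cap X_\tau^b)\setminus Z\big).
\end{align*}
The second pair is the mapping torus of a generator $\psi$ of $\mu_j$ acting on the first. So there is an exact sequence
\begin{equation}\label{eq:wang}
\cdots\to I^i(Z)\to I^i(z)\xrightarrow{\,1-\psi^*\,}I^i(z)\to I^{i+1}(Z)\to\cdots .
\end{equation}

Suppose that $0<a<a'<\tau$ are regular values with just one critical value $b$ between them.
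Morse theory for isolated critical orbits \cite[Chapter I, Section 7]{Chang} gives
\begin{equation}\label{eq:level}
H^*(X_\tau^{a'},X^a_\tau)\cong\bigoplus_{f_\tau(Z)=b}I^*(Z).
\end{equation}
The group $\Gamma$ permutes the summands in the same way as it permutes the circles.
The same decomposition holds in $S^1$-equivariant cohomology.

\section{Local cohomology of iterates of a Reeb orbit}

In this section we prove the following uniform bound.

\begin{theorem}\label{theorem:local}
There are constants $D_0$ and $p_0$ such that, for every $\tau>0$ and every critical circle $Z$ of $f_\tau$ with value in $[\tau/4,3\tau/4]$:
\begin{enumerate}
\item $\dim I^*(Z;\K)\le D_0$ for every field $\K$;
\item if $p\ge p_0$ is a prime not dividing the multiplicity of $Z$, then $I^*(Z;\Z_{(p)})$ is a finitely generated free $\Z_{(p)}$-module.
\end{enumerate}
\end{theorem}

We use three classical facts about the critical groups of an isolated critical point of a smooth function
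on a finite dimensional Riemannian manifold; see \cite{GM1} and \cite[Chapter I, Section 5]{Chang}.
\begin{itemize}
\item Over $\Z$ they are finitely generated.
\item They are constant in a smooth family of functions for which the critical point stays uniformly isolated.
\item They change only by a shift in degree when the function is restricted to a submanifold through the point,
provided that the gradient is tangent to the submanifold and that its tangent space contains the null space of the Hessian.
This is the shifting theorem.
\end{itemize}

\begin{lemma}\label{lemma:finitelymany}
Let $z$ range over the points of all the circles in Theorem \ref{theorem:local}.
Up to isomorphism and shifts in degree, only finitely many groups $I^*(z;\Z)$ occur.
\end{lemma}

\begin{proof}
Fix a simple Reeb orbit $\gamma$. Let $z$ correspond to an orbit $x$ of $\tau H$ which covers $\gamma$ with multiplicity $j$ on the level $r$.
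Consider those eigenvalues of the linearized Poincar\'e map of $\gamma$ which are $j$-th roots of unity.
Let $d$ be the least common multiple of their orders, with $d=1$ if there are none.
Then $d$ divides $j$, and $d$ takes only finitely many values as $j$ varies. Put $m:=j/d$.

Let $\Phi$ be the derivative at $x(0)$ of the time $1/m$ flow of $\tau H$.
Its eigenvalues are $1$ and the numbers $\zeta^d$, where $\zeta$ is an eigenvalue of the Poincar\'e map.
If $(\zeta^d)^m=1$ then $\zeta^d=1$ by the choice of $d$.
So $1+\Phi+\dots+\Phi^{m-1}$ is invertible, and $\ker(\Phi^m-1)=\ker(\Phi-1)$.
Thus every $1$-periodic solution of the linearized equation along $x$ has period $1/m$.
By (R1), the null space of the Hessian of $f_\tau$ at $z$ is fixed by $\mu_m$.

The gradient of $f_\tau|_{S_z}$ is tangent to the fixed set of $\mu_m$ in $S_z$, so the shifting theorem applies to this fixed set.
By \eqref{eq:iteration}, $I^*(z)$ is therefore a shift of $I^*(z')$.
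Here $z'$ is a critical point of $f_{\tau'}$ with $\tau'=\tau/m$, and it covers $\gamma$ with multiplicity $d$ on the same level $r$.

Now $r$ lies in the compact interval $\rho^{-1}([1/4,3/4])\subset(r_0,r_1)$, and $\tau'=dT_\gamma/h'(r)$ by \eqref{eq:period}.
So $\tau'$ lies in a compact interval which depends only on $\gamma$ and $d$.
Divide it into finitely many intervals on each of which $K=\lfloor B\tau'\rfloor$ is constant.
On each of these, the functions $f_{\tau'}$ form a smooth family on the fixed space $E_K$,
and $z'$ can be chosen to depend smoothly on $\tau'$.
Locally in $\tau'$ this point is uniformly isolated in its slice,
because $h''(r)\neq0$ and there are only finitely many simple Reeb orbits.
So $I^*(z';\Z)$ is constant on each interval. There are finitely many $\gamma$ and $d$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:local}]
By Lemma \ref{lemma:finitelymany} and the universal coefficient theorem,
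$\dim I^*(z;\K)$ is bounded independently of $z$ and $\K$. Part (1) now follows from \eqref{eq:wang}.

Choose $p_0$ so that none of the finitely many groups $I^*(z;\Z)$ has $p$-torsion for $p\ge p_0$.
Then $I^*(z;\Z_{(p)})$ is free.
If $p\nmid j$, then averaging over $\mu_j$ shows that the kernel and the cokernel of $1-\psi^*$
are both isomorphic to a direct summand of this module.
So they are free, and by \eqref{eq:wang} so is $I^*(Z;\Z_{(p)})$.
\end{proof}

Fix $\tau_0\ge5$ with $\tau_0/3>a_*$ and $\tau_0/12>L+1$.
We call a pair $(\tau,a)$ \emph{admissible} if $\tau\ge\tau_0$ and $a\in(\tau/3,2\tau/3)$ is a regular value of $f_\tau$.

\begin{corollary}\label{corollary:bound}
There is an integer $D\ge1$ such that $\dim V^*_\tau(a)\le D$ for every admissible pair and every field.
\end{corollary}

\begin{proof}
Pick a regular value $a'\in[a+L,a+L+1]$; note that $a'<3\tau/4$.
By Lemma \ref{lemma:vanishing} and the exact sequence of a triple, $V^*_\tau(a)$ injects into $H^*(X_\tau^{a'},X_\tau^a)$.
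By Lemma \ref{lemma:spacing}, at most $N(1+(L+1)/T)$ critical circles have values in $[a,a']$.
By \eqref{eq:level} and Theorem \ref{theorem:local}, each contributes at most $D_0$ to the dimension of this group.
\end{proof}

\section{Equality in the Smith inequality}

It is important that $D$ does not depend on the field, because we now choose the field in terms of $D$.
Fix an odd prime $p$ with
\begin{equation}\label{eq:prime}
p\ge p_0,\qquad p>|\Gamma|,\qquad pT>(N+1)(DL+1).
\end{equation}
Cohomology is now taken with coefficients in $\F_p$ unless we say otherwise.

Let $R:=H^*(B\mu_p)$. It is one dimensional in every degree $i\ge0$,
and multiplication by a generator $u\in R^2$ is injective.
Let $\mathfrak m\subset R$ be the ideal of elements of positive degree. We define
\[
M^*_\tau(a):=H^*_{\mu_p}(E^\tau,X^a_\tau).
\]
The element $c$ acts $R$-linearly on this module.

We use the following theorem of Smith and Borel \cite[Theorem VII.1.6]{Bredon}.
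Let $\mu_p$ act on a finite dimensional pair $(X,A)$ with finite dimensional cohomology. Then
\[
\dim H^*(X^{\mu_p},A^{\mu_p})\le\dim H^*(X,A),
\]
and equality holds exactly when $H^*_{\mu_p}(X,A)\to H^*(X,A)$ is surjective.
By \eqref{eq:iteration}, for a regular value $a>0$ of $f_\tau$ this says that
\begin{equation}\label{eq:smith}
\dim V^*_{\tau/p}(a/p)\le\dim V^*_\tau(a).
\end{equation}
We call $a$ \emph{saturated} if \eqref{eq:smith} is an equality.
In this case the Leray--Hirsch theorem shows that $M^*_\tau(a)$ is a free $R$-module
and that $M^*_\tau(a)/\mathfrak mM^*_\tau(a)=V^*_\tau(a)$.
Since $p$ does not divide the order of $c$, the quotient map has a $c$-equivariant section. Hence
\begin{equation}\label{eq:series}
\ch M^*_\tau(a)=\frac{\ch V^*_\tau(a)}{1-s},\qquad \dim M^d_\tau(a)=\sum_{i\le d}\dim V^i_\tau(a).
\end{equation}

\begin{lemma}\label{lemma:window}
There are $\tau\ge\tau_0$ and an open interval $\mathcal J\subset(\tau/3,2\tau/3)$ of length $DL+1$ such that:
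\begin{enumerate}
\item every regular value of $f_\tau$ in $\mathcal J$ is saturated;
\item no critical circle with value in $\mathcal J$ has multiplicity divisible by $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary \ref{corollary:bound}, $\dim V^*_\tau(a)$ has a maximum $D_p$ over all admissible pairs.
Suppose that it is attained at $(\tau_1,a_1)$.
Then it is attained at $(\tau_1,a)$ for all $a$ in some open interval $\mathcal J_1\subset(\tau_1/3,2\tau_1/3)$ of regular values.
Let $k\ge1$ and $\tau=p^k\tau_1$. For any regular value $a\in p^k\mathcal J_1$ of $f_\tau$, repeated use of \eqref{eq:smith} gives
\[
D_p=\dim V^*_{\tau_1}(a/p^k)\le\dim V^*_{\tau/p}(a/p)\le\dim V^*_\tau(a)\le D_p .
\]
So all these values are saturated.

Take $k$ so large that $p^k\mathcal J_1$ contains an open interval of length $pT$.
By Lemma \ref{lemma:spacing}, each simple Reeb orbit gives at most one critical circle
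which has its value in this interval and has multiplicity divisible by $p$.
Removing these at most $N$ values leaves an open subinterval of length at least $pT/(N+1)$.
This exceeds $DL+1$ by \eqref{eq:prime}.
\end{proof}

We fix such $\tau$ and $\mathcal J$, and drop $\tau$ from the notation.
The next lemma is the exact formula mentioned in the introduction.

\begin{lemma}\label{lemma:exact}
Let $a<a'$ be regular values in $\mathcal J$ with just one critical value between them.
Then $M^*(a')\to M^*(a)$ is injective, and
\[
\ch V^*(a)-\ch V^*(a')=(1-s)\,\ch H^*(X^{a'},X^a).
\]
\end{lemma}

\begin{proof}
Write $\mathcal X$ for the pair $(X^{a'},X^a)$.
By the equivariant form of \eqref{eq:level}, $H^*_{S^1}(\mathcal X)$ is a direct sum over critical circles.
The summand of a circle of multiplicity $j$ is the $\mu_j$-equivariant cohomology of the pair defining $I^*(z)$.
The generator $v\in H^2(BS^1)$ acts on this summand through $H^2(B\mu_j;\F_p)$, which is zero because $p\nmid j$.
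So $v$ acts as zero on $H^*_{S^1}(\mathcal X)$.

Up to homotopy, $\mathcal X$ and its Borel construction for $\mu_p$ are circle bundles
over its Borel construction for $S^1$. Their Euler classes are $v$ and $pv$.
So both Gysin sequences break up into short exact sequences. These are $c$-equivariant, and they give
\begin{equation}\label{eq:gysin}
\ch H^*_{\mu_p}(\mathcal X)=(1+s)\,\ch H^*_{S^1}(\mathcal X)=\ch H^*(\mathcal X).
\end{equation}
They also show that $H^*_{\mu_p}(\mathcal X)$ has the same finite dimension as $H^*(\mathcal X)$, so it is killed by a power of $u$.

Since $a'$ is saturated, $M^*(a')$ has no $u$-torsion.
So the connecting map $H^*_{\mu_p}(\mathcal X)\to M^{*+1}(a')$ of the triple $(E,X^{a'},X^a)$ vanishes, and the sequence
\[
0\to M^*(a')\to M^*(a)\to H^*_{\mu_p}(\mathcal X)\to0
\]
is exact. The formula follows from \eqref{eq:series} and \eqref{eq:gysin}.
\end{proof}

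\begin{lemma}\label{lemma:drift}
There is no degree $d$ such that $V^d(a)\ne0$ for every regular value $a\in\mathcal J$.
\end{lemma}

\begin{proof}
Suppose that there is such a $d$, and put $\nu(a):=\sum_{i\le d}\dim V^i(a)$. Then $1\le\nu(a)\le D$.

Let $a,a'\in\mathcal J$ be regular values with $a'\ge a+L$.
The map $M^*(a')\to M^*(a)$ is injective, by Lemma \ref{lemma:exact} applied at each critical value in between.
Its composition with $M^*(a)\to V^*(a)$ factors through $V^*(a')\to V^*(a)$, which is zero by Lemma \ref{lemma:vanishing}.
So its image lies in $\mathfrak mM^*(a)$. Comparing dimensions in degree $d$ and using \eqref{eq:series}, we get
\[
\nu(a')=\dim M^d(a')\le\dim M^d(a)-\dim V^d(a)\le\nu(a)-1 .
\]
The interval $\mathcal J$ has length $DL+1$ and contains only finitely many critical values.
So it contains regular values $a_0,\dots,a_D$ with $a_{i+1}\ge a_i+L$.
Then $\nu(a_D)\le\nu(a_0)-D\le0$, which is a contradiction.
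\end{proof}

\section{Proof of the main theorem}\label{section:mainproof}

So far the symmetry has played almost no role. It enters through the following standard fact about characters.

\begin{lemma}\label{lemma:induced}
Let $\Gamma'$ be a proper subgroup of $\Gamma$, and let $A$ be a finite dimensional representation of $\Gamma'$ over $\Q$.
Then the trace of $c$ on $\operatorname{Ind}_{\Gamma'}^\Gamma A$ is an integer divisible by $q$.
\end{lemma}

\begin{proof}
Every conjugate of $c$ generates $\langle c\rangle$.
If $c\notin\Gamma'$, then no conjugate of $c$ lies in $\Gamma'$, and the trace is zero.
If $c\in\Gamma'$, then the trace is the sum of $\tr(g^{-1}cg\,|\,A)$ over $g\in\Gamma/\Gamma'$.
Because $A$ is defined over $\Q$, all the generators of $\langle c\rangle$ have the same integer trace on it.
So the sum is $[\Gamma:\Gamma']\tr(c\,|\,A)$, and this index is a power of $q$ greater than $1$.
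\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:invariant}]
Suppose that $\partial W$ has finitely many simple Reeb orbits and that none of them is $\Gamma$-invariant.
We will show that $q$ divides $\chi(W^\Gamma)$.
Choose $p$ as in \eqref{eq:prime}, and choose $\tau$ and $\mathcal J$ as in Lemma \ref{lemma:window}.

Let $a<a'$ be regular values in $\mathcal J$ with just one critical value between them.
By \eqref{eq:level} and Theorem \ref{theorem:local}(2), the module $H^*(X^{a'},X^a;\Z_{(p)})$ is free.
Hence $\ch H^i(X^{a'},X^a;\F_p)$ is the trace of $c$ on $H^i(X^{a'},X^a;\Q)$.
By \eqref{eq:level}, this last representation is a direct sum of representations induced from the stabilizers of critical circles.
An element of $\Gamma$ which preserves a critical circle preserves the underlying simple Reeb orbit.
So all these stabilizers are proper subgroups, and by Lemma \ref{lemma:induced} the trace is divisible by $q$.
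Lemma \ref{lemma:exact} now gives
\[
\ch V^d(a)\equiv\ch V^d(a')\pmod{q\mathcal O}\qquad\text{for all }d .
\]

It follows that for each $d$ the class of $\ch V^d(a)$ in $\mathcal O/q\mathcal O$ is the same for all regular values $a\in\mathcal J$.
By Lemma \ref{lemma:drift}, $V^d(a)=0$ for at least one of these values.
So $\ch V^d(a)\in q\mathcal O$ for all $d$ and all regular $a\in\mathcal J$.
By Lemma \ref{lemma:euler}, $\chi(W^c)$ lies in $q\mathcal O\cap\Z=q\Z$, and so $q$ divides $\chi(W^\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
A non-zero vector fixed by $\Gamma$ would span an invariant complex line.
So $W^\Gamma=\{0\}$ and $\chi(W^\Gamma)=1$.
Suppose that there are only finitely many simple Reeb orbits.
By Theorem \ref{theorem:invariant}, one of them is $\Gamma$-invariant.
Parametrize it as a loop $x(t)=\sum_kx_ke^{2\pi ikt}$ of period $1$ whose velocity is a constant multiple of the Reeb field.

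Since $Y$ is invariant, unitary elements of $\Gamma$ preserve the Reeb field and anti-unitary ones reverse it.
So for each $g\in\Gamma$ there is a $\theta$ with $gx(t)=x(\theta+t)$ if $g$ is unitary, and $gx(t)=x(\theta-t)$ if $g$ is anti-unitary.
In both cases, comparing Fourier coefficients gives $gx_k=e^{2\pi ik\theta}x_k$ for every $k$.
Some $x_k$ is non-zero, and it spans a $\Gamma$-invariant complex line. This is a contradiction.
\end{proof}

\section{Space forms, mechanical systems and the two-sphere}\label{section:applications}

\begin{proof}[Proof of Corollary \ref{corollary:spaceforms}]
If $\Gamma$ is cyclic then it is diagonal in some unitary basis.
It then preserves an ellipsoid with rationally independent periods, and the contact form on the quotient has $n$ simple Reeb orbits.

Now suppose that $\Gamma$ is not cyclic. We first find a non-cyclic hyperelementary subgroup $\Gamma'$.
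If some Sylow subgroup is not cyclic, we take that subgroup.
Otherwise $\Gamma=A_1\rtimes A_2$, where $A_1$ and $A_2$ are cyclic of coprime orders \cite[Theorem 9.4.3]{Hall}.
The action of $A_2$ on $A_1$ is non-trivial, since $\Gamma$ is not cyclic.
So some Sylow subgroup $A_3$ of $A_2$ acts non-trivially, and we take $\Gamma'=A_1\rtimes A_3$.
If $\Gamma'$ preserved a complex line, it would act freely on the unit circle of that line and so would be cyclic.
Hence it has no invariant line.

Let $\alpha$ be a contact form defining the standard contact structure on the quotient.
After changing its sign if necessary, it lifts to $\varphi\alpha_0$,
where $\alpha_0$ is the standard form on $S^{2n-1}$ and $\varphi$ is a positive $\Gamma$-invariant function.
This is the contact form induced on the $\Gamma$-invariant star-shaped hypersurface $\{\sqrt{\varphi(y)}\,y:y\in S^{2n-1}\}$.
By Theorem \ref{theorem:main} applied to $\Gamma'$, it has infinitely many simple Reeb orbits.
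The covering is finite, so $\alpha$ has infinitely many too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:mechanical}]
Let $Q$ be the given orthogonal symmetry.
The closure of the group that it generates is a compact abelian Lie group preserving $U$, and elements of finite order are dense in it.
Having no real eigenvector is an open condition, so we can assume that $Q$ has finite order.

Write points of $\C^n$ as $\xi+i\eta$, and put
\[
\mathcal H:=\tfrac12|\eta|^2+U(\xi),\qquad W:=\{\mathcal H\le e,\ \xi\in\Omega\}.
\]
Then $W$ is a compact domain containing the origin.
The Reeb orbits on $\partial W$ will be the phase space trajectories of the periodic solutions of energy $e$, up to parametrization.
To see that $\partial W$ has restricted contact type, let $Y$ be the sum of the fibrewise radial vector field
and the cotangent lift of $\epsilon\nabla U$. Then $\mathcal L_Y\omega=\omega$ and
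\[
d\mathcal H(Y)=|\eta|^2+\epsilon|\nabla U|^2-\epsilon\,\nabla^2U(\eta,\eta).
\]
This is positive on $\partial W$ for small $\epsilon>0$, because $e$ is a regular value of $U$.

Let $\Gamma$ be generated by the complex linear extension of $Q$ and by complex conjugation.
It preserves $W$. It is $2$-hyperelementary, with $c$ a generator of the odd part of $\langle Q\rangle$.
A complex line preserved by conjugation is spanned by a real vector, and this cannot be an eigenvector of $Q$.
So Theorem \ref{theorem:main} applies.
Distinct phase space trajectories give the same curve in $\Omega$ only if they differ by time reversal,
so we get infinitely many geometrically distinct solutions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:quaternionic}]
The group generated by $J$ has order $4$, so it is $2$-hyperelementary.
If $Jy=\zeta y$ for some $y\ne0$, then $-y=J^2y=|\zeta|^2y$, which is impossible.
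So there is no invariant complex line, and Theorem \ref{theorem:main} applies.
\end{proof}

We finish by recovering the Bangert--Franks theorem.
Identify $\C^2$ with the quaternions, using right multiplication by $\mathbf i$ as the complex structure.
The map $y\mapsto(y\mathbf j\bar y,\;y\mathbf k\bar y)$ is a double cover from $S^3$ to the unit cotangent bundle of the round two-sphere.
It pulls the canonical contact form back to a constant multiple of $\alpha_0$.
The map $Jy:=y\mathbf j$ is anti-unitary, satisfies $J^2=-1$, and covers multiplication by $-1$ in the fibres.
The geodesic flow of any Riemannian or reversible Finsler metric on $S^2$ is the Reeb flow of the canonical form
multiplied by a positive function which is even in the fibres.
So it lifts to the Reeb flow on a $J$-invariant star-shaped hypersurface in $\C^2$.
By Corollary \ref{corollary:quaternionic}, the metric has infinitely many closed geodesics.

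\begin{thebibliography}{CHHL2}

\bibitem[AZ]{AZ}
H.~Amann and E.~Zehnder,
\emph{Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 539--603.

\bibitem[Ba]{Bangert}
V.~Bangert,
\emph{On the existence of closed geodesics on two-spheres},
Internat. J. Math. \textbf{4} (1993), 1--10.

\bibitem[Br]{Bredon}
G.~E.~Bredon,
\emph{Introduction to compact transformation groups},
Academic Press, 1972.

\bibitem[Ch]{Chang}
K.-C.~Chang,
\emph{Infinite dimensional Morse theory and multiple solution problems},
Birkh\"auser, 1993.

\bibitem[CDZ]{CDZ}
Z.~Chen, S.~Deng and H.~Zhang,
\emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces},
arXiv:2610.21054.

\bibitem[CGG1]{CGG1}
E.~\c{C}ineli, V.~L.~Ginzburg and B.~Z.~G\"urel,
\emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures},
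arXiv:2410.13093.

\bibitem[CGG2]{CGG2}
E.~\c{C}ineli, V.~L.~Ginzburg and B.~Z.~G\"urel,
\emph{Filtered symplectic homology and closed Reeb orbits},
arXiv:2606.13372.

\bibitem[CGGM]{CGGM}
E.~\c{C}ineli, V.~L.~Ginzburg, B.~Z.~G\"urel and M.~Mazzucchelli,
\emph{Invariant sets and hyperbolic closed Reeb orbits},
arXiv:2309.04576.

\bibitem[CZ]{CZ}
C.~Conley and E.~Zehnder,
\emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V.~I.~Arnold},
Invent. Math. \textbf{73} (1983), 33--49.

\bibitem[CHHL1]{CHHL1}
D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings and H.~Liu,
\emph{Contact three-manifolds with exactly two simple Reeb orbits},
Geom. Topol. \textbf{27} (2023), 3801--3831.

\bibitem[CHHL2]{CHHL2}
D.~Cristofaro-Gardiner, U.~Hryniewicz, M.~Hutchings and H.~Liu,
\emph{Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture},
arXiv:2310.07636.

\bibitem[Fr]{Franks}
J.~Franks,
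\emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms},
Invent. Math. \textbf{108} (1992), 403--418.

\bibitem[GG]{GG}
V.~L.~Ginzburg and B.~Z.~G\"urel,
\emph{Local Floer homology and the action gap},
J. Symplectic Geom. \textbf{8} (2010), 323--357.

\bibitem[GS]{GS}
V.~L.~Ginzburg and J.~Shon,
\emph{On the filtered symplectic homology of prequantization bundles},
Internat. J. Math. \textbf{29} (2018), 1850071.

\bibitem[GM1]{GM1}
D.~Gromoll and W.~Meyer,
\emph{On differentiable functions with isolated critical points},
Topology \textbf{8} (1969), 361--369.

\bibitem[GM2]{GM2}
D.~Gromoll and W.~Meyer,
\emph{Periodic geodesics on compact Riemannian manifolds},
J. Differential Geom. \textbf{3} (1969), 493--510.

\bibitem[Ha]{Hall}
M.~Hall,
\emph{The theory of groups},
Macmillan, 1959.

\bibitem[Hi]{Hingston}
N.~Hingston,
\emph{Equivariant Morse theory and closed geodesics},
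J. Differential Geom. \textbf{19} (1984), 85--116.

\bibitem[HM]{HM}
U.~Hryniewicz and L.~Macarini,
\emph{Local contact homology and applications},
J. Topol. Anal. \textbf{7} (2015), 167--238.

\bibitem[Mc]{McLean}
M.~McLean,
\emph{Local Floer homology and infinitely many simple Reeb orbits},
Algebr. Geom. Topol. \textbf{12} (2012), 1901--1923.

\bibitem[Op]{OpenAI}
OpenAI,
\emph{Infinitely many closed geodesic images on every Riemannian sphere},
preprint, 2026, github.com/openai/math.

\bibitem[Se]{Serre}
J.-P.~Serre,
\emph{Linear representations of finite groups},
Springer, 1977.

\bibitem[Sh]{Shelukhin}
E.~Shelukhin,
\emph{On the Hofer--Zehnder conjecture},
Ann. of Math. (2) \textbf{195} (2022), 775--839.

\bibitem[Us]{Usher}
M.~Usher,
\emph{Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds},
Israel J. Math. \textbf{184} (2011), 1--57.

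\bibitem[Wa]{Wasserman}
A.~G.~Wasserman,
\emph{Equivariant differential topology},
Topology \textbf{8} (1969), 127--150.

\end{thebibliography}

\end{document}
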